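\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\title{Hexagon Pegs and Triangle Coincidences}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\def\startproof{\medskip\noindent{\bf Proof: }}
\def\endproof{$\spadesuit$\medskip}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\F{\mathbb{F}}
\def\re{\mathop{\rm Re}}

\begin{document}

\maketitle
\begin{abstract}
We solve the affine peg problem for ovals: a finite set has an affine copy on every convex $C^2$ loop of positive curvature if and only if it lies on an ellipse and has at most $6$ points. The proof starts with an integral formula for moving hexagons and ends with a divisibility argument in Floer theory. We then use the same formula to show that every Jordan loop, however rough, has pairs of inscribed triangles which share a Steiner ellipse, at a positive measure set of relative angles.
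\end{abstract}

\section{Introduction}

A {\it Jordan loop\/} is a subset of the plane homeomorphic to a circle. The {\it Square Peg Problem\/}, posed by Toeplitz in 1911, asks whether each Jordan loop passes through the corners of some square. In general, a peg problem fixes a group of transformations of the plane and asks which finite sets the group can move onto every loop in a given class. The survey [{\bf M1}] gives the history.

For the group of similarities there has been much progress. Tao [{\bf T}] and Schwartz [{\bf S}] found integral formulas for moving squares and rectangles. Akopyan and Avvakumov [{\bf AA}] inscribed every cyclic quadrilateral in every smooth convex loop, and Matschke [{\bf M2}] inscribed every isosceles trapezoid in every convex loop. Greene and Lobb [{\bf GL1}], [{\bf GL2}] brought in symplectic geometry and inscribed every cyclic quadrilateral in every smooth Jordan loop. Asano and Ike [{\bf AI}] inscribed every rectangle in every rectifiable loop. For arbitrary Jordan loops, [{\bf GL4}] gives a set of aspect ratios of positive measure. The Square Peg Problem remains open, and we do not settle it here.

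This paper concerns the affine group. This group has dimension $6$, so hexagons take over the role of quadrilaterals. Besicovitch [{\bf B}] showed that every convex loop has an inscribed affine image of the regular hexagon. Vre\'cica and \v Zivaljevi\'c [{\bf VZ}] proved a version for smooth Jordan loops in which the hexagon may collapse into a line. Makeev [{\bf Mak}] has results on certain pentagons and hexagons in convex loops. As far as we know, the general hexagon has not been treated, even for smooth convex loops.

Say that a finite set {\it fits\/} a loop $\gamma$ if some invertible affine map carries it into $\gamma$. An {\it oval\/} is a convex $C^2$ loop whose curvature is everywhere positive. Here is our main result.

\begin{theorem}
\label{main}
A finite set fits every oval if and only if it lies on an ellipse and has at most $6$ points.
\end{theorem}

Up to affine maps there is a $5$-dimensional family of hexagons on ellipses. Theorem \ref{main} is the affine counterpart of the theorem on cyclic quadrilaterals.

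Call a convex hexagon {\it stout\/} if every two adjacent interior angles add up to more than $\pi$. This is an affine invariant condition, and it holds for all centrally symmetric hexagons. For stout hexagons we need no smoothness.

\begin{theorem}
\label{convex}
Every stout hexagon on an ellipse fits every convex loop.
\end{theorem}
Some extra hypothesis is needed here. In \S \ref{sharp} we give a hexagon on a circle which does not fit a triangle.

Now we turn to arbitrary Jordan loops. The {\it Steiner ellipse\/} of a triangle is the ellipse which passes through the vertices and is centered at the centroid. For $0<\theta<2\pi/3$, the {\it hexagram\/} $S_\theta$ consists of the cube roots of unity together with their rotations through the angle $\theta$. To say that $S_\theta$ fits $\gamma$ is to say that $\gamma$ has two inscribed triangles with the same Steiner ellipse, one turned by the affine angle $\theta$ relative to the other. We think of this as a coincidence among the inscribed triangles. Let $E(\theta)$ be the largest area of the common ellipse of such a pair, and let $E(\theta)=0$ if there is no such pair.

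\begin{theorem}
\label{jordan}
Let $\gamma$ be any Jordan loop, and let $A$ be the area it encloses. Then
$$\frac{3}{2\pi}\int_0^{2\pi/3} E(\theta)\,d\theta \geq \frac{A}{2}.$$
In particular, $S_\theta$ fits $\gamma$ for a set of angles of measure at least $\sqrt 3 A/(4M)$, where $M$ is the largest area of a triangle inscribed in $\gamma$.
\end{theorem}
The theorem does not say which angles occur.

The idea of turning inscriptions into intersections of two Lagrangian tori is due to Greene and Lobb, who also used it in [{\bf GL3}] for complex polynomial maps. The identity which makes it work for hexagons is a form of the classical fact that $6$ points on a conic are self-associated. See [{\bf EP}]. In the quadrilateral problem the two tori meet cleanly along the circle of degenerate solutions. Our tori are tangent along this circle. We show that the tangency is a circle of monkey saddles, and that such a circle cannot account for the holomorphic discs on the two tori. For Theorem \ref{jordan} we follow the plan of [{\bf GL4}], which is to differentiate a Floer-theoretic quantity with respect to the angle.

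In \S 2 we build the tori. In \S 3 we prove Theorems \ref{main} and \ref{convex}. In \S 4 we prove Theorem \ref{jordan}.

\newpage

\section{The Integral Formula}

\subsection{The Weights}

We identify the plane with $\C$. After an affine change, a hexagon on an ellipse has vertices $P_j=e^{i\phi_j}$ with $0 \leq \phi_1<\dots<\phi_6<2\pi$.

\begin{lemma}
\label{weights}
There are positive numbers $w_1,\dots,w_6$ such that
$$\sum_j (-1)^j w_j P_j^k=0 \quad \hbox{for } |k| \leq 2, \hskip 25pt
c:=\sum_j (-1)^j w_j P_j^3 \neq 0.$$
\end{lemma}

\startproof
Define $w_j$ by
$$(-1)^j w_j=\prod_{l \neq j}\frac{1}{\sin((\phi_j-\phi_l)/2)}.$$
Exactly $6-j$ factors are negative, so $w_j>0$. Let $\Phi=\sum \phi_l$. Since
$$P_j-P_l=2i\, e^{i(\phi_j+\phi_l)/2}\sin((\phi_j-\phi_l)/2),$$
we have
$$(-1)^j w_j=32i\,e^{i\Phi/2}\,\frac{P_j^2}{\prod_{l \neq j}(P_j-P_l)}.$$
By Lagrange interpolation, $\sum_j P_j^m/\prod_{l \neq j}(P_j-P_l)$ equals $0$ for $0 \leq m \leq 4$ and equals $1$ for $m=5$. Now take $m=k+2$.
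\endproof

Let $V_\R$ be the space of real valued affine functions on the plane. On the unit circle, a product of two such functions is a trigonometric polynomial of degree at most $2$. So, for all $f,g \in V_\R$,
\begin{equation}
\label{key}
\sum_{j\ {\rm odd}} w_j f(P_j)g(P_j)=\sum_{j\ {\rm even}} w_j f(P_j)g(P_j).
\end{equation}
The common value defines an inner product $\langle f,g \rangle$ on $V_\R$.

Here is the geometric meaning. Let $f_t+ig_t$ be a closed path of affine maps, and let $A_j$ be the signed area enclosed by the path of the $j$th vertex. Applying Equation \ref{key} to $f_t$ and $dg_t/dt$, and integrating, we get
\begin{equation}
\label{area}
w_1A_1+w_3A_3+w_5A_5=w_2A_2+w_4A_4+w_6A_6.
\end{equation}
This is the hexagon version of the formulas in [{\bf T}] and [{\bf S}].

\subsection{The Two Tori}

Let $V=V_\R \otimes \C$ be the space of all real-affine maps $F:\C \to \C$, invertible or not. Evaluation at $P_1,P_3,P_5$ identifies $V$ with $\C^3$, and so does evaluation at $P_2,P_4,P_6$. Both identifications are complex linear. By Equation \ref{key}, both give $V$ the same Hermitian form $\sum w_j|z_j|^2$ and hence the same symplectic form $\sum w_j\,dx_j \wedge dy_j$. We write $J$ for the complex structure of $V$.

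Let $\gamma$ be a smooth Jordan loop enclosing area $A$. Define
$$L=\{F:\ F(P_1),F(P_3),F(P_5) \in \gamma\},$$
$$L'=\{F:\ F(P_2),F(P_4),F(P_6) \in \gamma\}.$$
Each of these is the product $\gamma \times \gamma \times \gamma$ in its own coordinates, so each is a Lagrangian torus. The set $L \cap L'$ consists of the affine maps which carry the hexagon into $\gamma$. It contains the circle $\Delta$ of constant maps with value in $\gamma$. We call $\Delta$ the {\it diagonal\/}.

We write the group $H_1(L) \oplus H_1(L')=\Z^6$ multiplicatively. The generator $x_j$ is the class in which the $j$th vertex goes once counterclockwise around $\gamma$. A disc bounding $x_j$ has symplectic area $w_jA$.

\begin{lemma}
\label{discs}
Every nonconstant $J$-holomorphic disc with boundary on $L$ or on $L'$ is regular and has Maslov index at least $2$. Through each point of $L$ there pass exactly three discs of index $2$, with classes $x_1,x_3,x_5$. The same goes for $L'$, with classes $x_2,x_4,x_6$.
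\end{lemma}

\startproof
In product coordinates, each component of a disc is either constant or a finite Blaschke product followed by the Riemann map onto the interior of $\gamma$. The Maslov index is twice the sum of the three degrees. The linearized problem splits into three line bundle problems of non-negative index, so it is surjective. A disc of index $2$ has one component of degree $1$ and two constant components.
\endproof

\subsection{The Diagonal}

Using Weinstein's theorem, we identify a neighborhood of $L$ in $V$ with a neighborhood of the zero section of $T^*L$.

\begin{lemma}
\label{monkey}
Suppose that $\gamma$ is a smooth oval. Near $\Delta$, the torus $L'$ is the graph of $dG$ for a function $G$ on $L$. There are coordinates $(t,\zeta) \in (\R/2\pi\Z) \times \C$ on a neighborhood of $\Delta$ in $L$ such that $\Delta=\{\zeta=0\}$ and
$$G=\re (\zeta^3)+O(|\zeta|^4).$$
\end{lemma}

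\startproof
Fix a point of $\Delta$. Move $\gamma$ rigidly so that this point is $0$ and $\gamma$ is locally the graph of a function $k(x)=\kappa x^2/2+O(x^3)$ with $\kappa>0$. A nearby map $f+ig$ lies in $L$ exactly when $g(P_j)=k(f(P_j))$ for odd $j$. So $L$ is locally a graph $g=g_L(f)$ over $V_\R$, with $g_L(f)=O(|f|^2)$. In the same way, $L'$ is a graph $g=g_{L'}(f)$, defined by the even indices. In particular, $L$ and $L'$ are tangent at every point of $\Delta$.

It follows that, near $\Delta$, the torus $L'$ is the graph of a closed $1$-form which vanishes to second order along $\Delta$. A tubular neighborhood retracts onto $\Delta$, so this form is $dG$, where $G$ vanishes to third order along $\Delta$.

Up to an error $O(|f|^3)$, the value of $dG$ at the point of $L$ over $f$ is the symplectic pairing with the displacement from $L$ to $L'$. That is, it equals $\pm\langle g_{L'}(f)-g_L(f),\cdot\,\rangle$, where the sign depends only on conventions. Using the even form of the inner product for $g_{L'}$ and the odd form for $g_L$, we get
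$$\langle g_{L'}(f)-g_L(f),f \rangle=\frac{\kappa}{2}\sum_j (-1)^jw_j f(P_j)^3+O(|f|^4).$$
By Euler's identity, the cubic Taylor term of $G$ is $\pm 1/3$ times the cubic on the right.

Write $f(P)=s+\re(\zeta P)$. On the unit circle, $f^3$ is the sum of $\re(\zeta^3P^3)/4$ and a trigonometric polynomial of degree at most $2$. By Lemma \ref{weights}, the cubic term of $G$ is
$$\pm \frac{\kappa}{24}\re(c\,\zeta^3).$$

Now parametrize $\gamma$ by arc length, and let $(t,\zeta)$ denote the point of $L$ whose $j$th vertex has parameter $t+\re(\zeta P_j)$ for odd $j$. We have shown that
$$G=\pm\frac{\kappa(t)}{24}\re(c\,\zeta^3)+O(|\zeta|^4).$$
Since $\kappa>0$ and $c \neq 0$, the function $\pm\kappa(t)c/24$ has a smooth periodic cube root. We absorb this into $\zeta$ and rescale $t$.
\endproof

\newpage

\section{The Convex Case}

\subsection{A Perturbation}

In this section and the next two, $\gamma$ is a smooth oval. Our goal is the following result.

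\begin{lemma}
\label{more}
The set $L \cap L'$ contains a nonconstant map.
\end{lemma}

We suppose that $L \cap L'=\Delta$ and derive a contradiction. Let $\beta$ be a smooth bump function on $\C$ which equals $1$ on the unit disc and vanishes outside the disc of radius $2$. For $0<\epsilon \ll \delta \ll 1$, define
$$G'=G+\beta(\zeta/\delta)\Big(\re(\zeta^3)-G+3\epsilon^2\re \zeta+\epsilon^4\cos t\Big).$$
This is $C^2$-close to $G$ and agrees with $G$ when $|\zeta| \geq 2\delta$. For $|\zeta| \leq \delta$,
\begin{equation}
\label{model}
G'=\re(\zeta^3+3\epsilon^2\zeta)+\epsilon^4\cos t.
\end{equation}

Let $R=\F_2[h,h^{-1}]$ be the group ring of $H_1(\Delta)$.

\begin{lemma}
\label{morse}
Near $\Delta$, the function $G'$ has exactly four critical points. Two have index $1$ and two have index $2$. Its Morse complex with coefficients in $R$ is the direct sum of two copies of the complex $R \to R$ given by multiplication by $1+h$.
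\end{lemma}

\startproof
When $|\zeta| \geq \delta$, the gradient of $G'$ in the $\zeta$ direction has length $3|\zeta|^2+O(|\zeta|^3)+O(\epsilon^2)$, which is nonzero. When $|\zeta| \leq \delta$ we use Equation \ref{model}. The critical points are given by $\zeta=\pm i\epsilon$ and $t \in \{0,\pi\}$. The first summand has a nondegenerate saddle at $\pm i\epsilon$, with critical value $0$. This gives the indices.

We use the product metric. A gradient line joining two critical points changes $G'$ by at most $2\epsilon^4$, so it cannot cross the shell $\delta/2 \leq |\zeta| \leq \delta$. Its $\zeta$ component is therefore a gradient line of the first summand which joins critical points with equal values. Hence $\zeta$ is constant. What remains is two copies of the Morse complex of $\cos t$ on the circle. In each copy, the two gradient lines differ by a generator of $H_1(\Delta)$.
\endproof

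Let $L''$ be the torus obtained from $L'$ by replacing the graph of $dG$ with the graph of $dG'$. We have $L''=\psi(L')$ for a Hamiltonian diffeomorphism $\psi$ supported near $\Delta$. The tori $L$ and $L''$ meet transversely in four points. Lemma \ref{discs} holds for $L''$ with the complex structure $\psi_*J$.

\subsection{The Floer Complex}

Define the {\it valuation\/} of a monomial by
$$\nu(x_1^{n_1}\cdots x_6^{n_6})=A\sum w_jn_j.$$
Let $\Lambda$ be the ring of formal sums of monomials, with coefficients in $\F_2$, which have finitely many terms of valuation below any given bound. The {\it leading form\/} of a nonzero element is the sum of its terms of least valuation. This is a Laurent polynomial. The ring of Laurent polynomials is a domain, so the leading form of a product is the product of the leading forms.

Choose a generic path of compatible almost complex structures from $J$ to $\psi_*J$, close to $J$ outside the support of $\psi$ and equal to $J$ outside a compact set. We consider holomorphic strips with one side on $L$ and the other on $L''$.

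Join a base point of $L$ to each of the four intersection points by a path in $L$ near $\Delta$, and lift these paths to the graph $L''$. Using these paths, we close up the two sides of a strip and get a monomial in $x_1,\dots,x_6$. By Stokes' theorem, the energy of a strip is the valuation of its monomial plus the difference of two critical values of $G'$.

Let $C$ be the free $\Lambda$-module on the four intersection points. Let $\partial:C \to C$ count the strips of index $1$ modulo translation, each weighted by its monomial. We use two standard facts.

\medskip
\noindent
{\bf Fact A:} Suppose that all nonconstant holomorphic discs on the two Lagrangians are regular and have Maslov index at least $2$. Then $\partial^2$ is multiplication by the sum of the monomials of the index $2$ discs through a point of each Lagrangian.

\medskip
This is Oh's formula [{\bf O1}]. The only ends of a one-dimensional space of strips, besides broken strips, are constant strips with one index $2$ disc attached. Oh assumes monotonicity. This serves to bound the index of discs, which we have done in Lemma \ref{discs}, and to make the counts finite, which the ring $\Lambda$ makes unnecessary. See [{\bf CO}] and [{\bf FOOO1}] for the non-monotone setting. In our case, Fact A says that
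\begin{equation}
\label{curved}
\partial^2=(x_1+\dots+x_6)\,{\rm Id}.
\end{equation}

\noindent
{\bf Fact B:} Let $N$ be a small tubular neighborhood of $\Delta$ in $V$. There is some $e>0$, independent of $\delta$ and $\epsilon$ once these are small, such that every strip of energy less than $e$ stays in $N$. The strips in $N$ define a complex over the group ring of $H_1(N)$, graded by the Morse index. Its homology is the Morse homology of $G'$ with the same coefficients.

\medskip
The first statement comes from the monotonicity lemma, because $L$ and $L'$ are disjoint near $\partial N$. The rest is the computation of local Floer homology in [{\bf F}], [{\bf O2}] and [{\bf P}]. It applies because $G'$ is $C^2$-small near $\Delta$.

\subsection{The Divisibility Argument}

The circle $\Delta$ has class $x_1x_3x_5$ in $L$ and class $x_2x_4x_6$ in $L'$. The two sides of a strip in $N$ go around $N$ equally often, in opposite directions. So the monomial of such a strip is a power of
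$$h=\frac{x_1x_3x_5}{x_2x_4x_6}.$$
This identifies $R$ with a subring of $\Lambda$. Note that $\nu(h)=0$, by the case $k=0$ of Lemma \ref{weights}. A strip which leaves $N$ has energy at least $e$. Its monomial has positive valuation once $2\epsilon^4<e$.

Since the tori are orientable, $\partial$ reverses the parity of the Morse index. Thus $\partial$ consists of two $2 \times 2$ matrices $X$ and $Y$, which go in opposite directions between the generators of index $1$ and those of index $2$. The local differential of Fact B goes in just one of these directions. We label so that this is the direction of $X$. Then
$$X=X_0+(\hbox{terms of positive valuation}),$$
where $X_0$ has entries in $R$. By Fact B and Lemma \ref{morse}, the cokernel of $X_0$ is $(R/(1+h))^2$. Since $R$ is a principal ideal domain,
$$\det X_0=h^k(1+h)^2$$
for some integer $k$. This is the leading form of $\det X$.

By Equation \ref{curved}, we have $\det X \det Y=(x_1+\dots+x_6)^2$. Let $I$ be the set of indices $j$ for which $w_j$ is smallest. Taking leading forms, we see that
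\begin{equation}
\label{divides}
1+h \quad \hbox{divides} \quad \Big(\sum_{j \in I}x_j\Big)^2
\end{equation}
in the ring of Laurent polynomials.

Choose $j \in I$, and choose $l \neq j$ with the same parity as $j$. Substitute $x_j=y$ and $x_l=1/y$, and set the other four variables equal to $1$. Then $1+h$ becomes $0$. The sum over $I$ becomes a Laurent polynomial which contains the term $y$, so its square is nonzero. This contradicts Equation \ref{divides} and proves Lemma \ref{more}.

\subsection{Limits of Hexagons}

\begin{lemma}
\label{oval}
The hexagon $\{P_j\}$ fits every oval.
\end{lemma}

\startproof
An affine map of rank $1$ identifies the $P_j$ at most in pairs, so it sends them to at least $3$ distinct collinear points. An oval has no such triple. Thus every nonconstant affine map which carries the hexagon into an oval is invertible. With Lemma \ref{more}, this settles the smooth case.

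In general, let $\gamma_n$ be smooth ovals converging to $\gamma$ in the $C^2$ topology, and let $F_n$ be invertible affine maps carrying the hexagon into $\gamma_n$. On a subsequence, $F_n$ converges to an affine map $F$ which carries the hexagon into $\gamma$. We just have to show that $F$ is not constant.

Suppose that it is. For each $n$, choose Euclidean coordinates centered at $F_n(P_1)$ in which $\gamma_n$ is locally the graph of $\kappa_nx^2/2+o(x^2)$. The error is uniform in $n$, and $\kappa_n \to \kappa>0$. Write $F_n=f_n+ig_n$ and let $s_n=\max_j|f_n(P_j)|$. On a subsequence, $f_n/s_n$ converges to an affine function $f$. This function is not constant, because $f(P_1)=0$ and $\max_j |f(P_j)|=1$. Also, $g_n/s_n^2$ converges to an affine function $g$ with
$$g(P_j)=\frac{\kappa}{2}f(P_j)^2, \hskip 20pt j=1,\dots,6.$$
But on the unit circle, $g-\kappa f^2/2$ is a trigonometric polynomial of degree exactly $2$. It has at most $4$ zeros. This is a contradiction.
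\endproof

\noindent
{\bf Proof of Theorem \ref{main}:}
A set of at most $6$ points on an ellipse is contained in a hexagon on that ellipse. By Lemma \ref{oval}, it fits every oval.

Conversely, suppose that a set fits every oval. It fits the circle, so it lies on an ellipse. It also fits the loop
$$y^2=x-x^3, \hskip 20pt 0 \leq x \leq 1.$$
This loop is an oval: the function $y^2-x+x^3$ has positive definite Hessian for $x>0$, and near the origin the loop is $x=y^2+O(y^6)$. By B\'ezout's theorem, an ellipse meets this irreducible cubic in at most $6$ points.
\endproof

\noindent
{\bf Proof of Theorem \ref{convex}:}
Let $K$ be a compact convex set whose boundary contains all the $P_j$. No point of $K$ lies strictly beyond the lines of two adjacent edges of the hexagon, because then their common vertex would be interior to $K$. So a point of $K$ which lies beyond some edge is in the region bounded by this edge and the lines of the two neighboring edges. For a stout hexagon these six regions are triangles. Hence the area of $K$ is at most a constant $B$ which depends only on the hexagon.

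Given a convex loop $\gamma$, choose ovals $\gamma_n \to \gamma$ enclosing areas $A_n \to A>0$. Choose invertible affine maps $F_n$ carrying the hexagon into $\gamma_n$. Applying our bound to the region inside $F_n^{-1}(\gamma_n)$, we get $|\det F_n| \geq A_n/B$. So a subsequence of $\{F_n\}$ converges to an invertible map, and this map carries the hexagon into $\gamma$.
\endproof

\subsection{An Example}
\label{sharp}

Here we show that Theorem \ref{convex} fails without the word {\it stout\/}. Suppose that the vertices of a strictly convex hexagon lie on a triangle. A side of the triangle contains at most two vertices, so each side contains exactly two. Thus the sides extend three alternate edges of the hexagon. For each of the other three edges, the two adjacent interior angles add up to more than $\pi$.

Now take five vertices on the unit circle very close to $1$, and take $-1$ as the sixth. This hexagon has two long edges. They are adjacent, so each triple of alternate edges contains one of them. The two angles on a long edge add up to nearly $\pi/2$. Hence the hexagon does not fit a triangle.

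\newpage

\section{The General Case}

\subsection{A Circle Action}

The goal of this chapter is to prove Theorem \ref{jordan}. We first treat a real analytic Jordan loop $\gamma$, not necessarily convex, and then take a limit.

For the hexagram $S_\theta$, with the cube roots of unity as the odd vertices, we can take all the weights equal to $1$. To see this directly, write
$$F(z)=u+az+b\overline z.$$
The sum of $|F|^2$ over the vertices of any equilateral triangle inscribed in the unit circle is $3(|u|^2+|a|^2+|b|^2)$. So the symplectic form on $V$ and the torus $L$ do not depend on $\theta$.

Define $R_\theta:V \to V$ by $(R_\theta F)(z)=F(e^{-i\theta}z)$. Then $L'=R_\theta L$. The map $R_\theta$ fixes $u$ and rotates $a$ and $b$ in opposite directions. With a suitable choice of sign, it is the Hamiltonian flow of
$$H=\pm\frac 32(|a|^2-|b|^2)=\pm\frac 32 \det F.$$
The image of the unit disc under $F$ has area $\pi|\det F|$. Therefore
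\begin{equation}
\label{mE}
m(\theta):=\max_{L \cap R_\theta L}|H|=\frac{3}{2\pi}E(\theta).
\end{equation}
All the flows we use are generated by functions of $H$. They preserve the norm on $V$, so we may cut them off outside a large ball.

\subsection{The Boundary Depth}

The torus $L$ is now monotone, and its discs have areas in $A\Z$. Give $L$ the rank one local system $\rho$ over $\F_4$ whose holonomies around the three factors are $(\lambda,1,1)$, where $\lambda \neq 0,1$. Given a Hamiltonian diffeomorphism $\varphi$, we give $\varphi L$ the local system $\varphi_*\rho$.

Suppose that $\varphi L$ is transverse to $L$. We weight each strip by its holonomy times $T^{\rm energy}$, where $T$ is a formal variable. The disc terms of the two tori are equal and cancel, so we get a chain complex over the Novikov ring of series $\sum c_iT^{e_i}$ with $c_i \in \F_4$ and $0 \leq e_i \to \infty$. Its homology is a torsion module, because $L$ is displaceable. The {\it boundary depth\/} $d(\varphi)$ is the least $d \geq 0$ such that $T^d$ annihilates the homology.

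The Liouville form has a primitive with values in $\R/A\Z$ on each of the two tori. The {\it action\/} of an intersection point is the difference of these two primitives. We use the following standard properties. See [{\bf U}] and [{\bf FOOO2}] for the first two, and [{\bf O2}] for the third.

\begin{enumerate}
\item If $\psi$ is the time one map of a Hamiltonian $K$, then
$$|d(\psi\varphi)-d(\varphi)| \leq \max K-\min K.$$
In particular, $d$ extends continuously to the non-transverse case.
\item Either $d(\varphi)=0$, or $d(\varphi)$ is congruent mod $A$ to the difference of the actions of two points of $L \cap \varphi L$.
\item Suppose that $\varphi L=L$, and fix a small $\eta>0$. Perturb $\varphi L$ using a sufficiently small Morse function on $L$. Then every strip counted by the differential has energy less than $\eta$ or greater than $A-\eta$. Those of the first kind give the Morse differential, twisted by the quotient of the two local systems.
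\end{enumerate}

We abbreviate $d(\theta)=d(R_\theta)$. By Property 1, this is a Lipschitz function.

\begin{lemma}
\label{ends}
We have $d(0) \geq A$ and $d(2\pi/3)=0$.
\end{lemma}

\startproof
When $\theta=0$ the two local systems agree. We apply Property 3 with a perfect Morse function on the torus. The Morse differential vanishes, so the Floer differential $\partial$ is divisible by $T^{A-\eta}$. The kernel of $\partial$ is a nonzero free direct summand of the complex, and the image lies in $T^{A-\eta}\ker \partial$. Hence the boundary depth is at least $A-\eta$. Now let $\eta \to 0$.

The map $R_{2\pi/3}$ preserves $L$ and permutes its three factors cyclically. So it carries $\rho$ to a different local system. The Morse complex of a torus, twisted by a nontrivial rank one local system, is acyclic. Let $\partial_0$ be the low energy part of $\partial$. Taking the Morse function small, and rescaling a contraction of the Morse complex by its critical values, we get a map $\sigma$ over the Novikov ring with $\partial_0\sigma+\sigma\partial_0=T^\eta$. Then
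$$\partial\sigma+\sigma\partial=T^\eta({\rm Id}+Z),$$
where every entry of $Z$ is divisible by a positive power of $T$. The map ${\rm Id}+Z$ is an invertible chain map, so $T^\eta$ annihilates the homology. Again let $\eta \to 0$.
\endproof

\subsection{The Differential Version}

\begin{lemma}
\label{slope}
At each point of differentiability, $|d'(\theta)| \leq 2m(\theta)$.
\end{lemma}

\startproof
Fix $\theta$ and $\eta>0$, and put $m=m(\theta)$. Choose a smooth function $\chi$ such that $\chi(r)=r$ for $|r| \leq m+\eta$ and $|\chi| \leq m+2\eta$ everywhere. Given a small number $\tau$ and $s \in [0,1]$, let $\psi_s$ be the time $\tau$ map of the Hamiltonian
$$(1-s)H+s\chi(H).$$
Let $L_s=\psi_sR_\theta L$. Note that $L_0=R_{\theta+\tau}L$.

The part of $L$ where $|H| \geq m+\eta$ is compact and disjoint from $R_\theta L$. If $\tau$ is small enough, this part is disjoint from every $L_s$. The region $|H|<m+\eta$ is invariant under all our flows, and there the Hamiltonian does not depend on $s$. So the set $L \cap L_s$ does not depend on $s$, and neither do the differences of the actions of its points.

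The set $L \cap L_0$ is compact and real analytic. It has finitely many components, and each is connected by piecewise smooth paths. The action is constant along such paths, so it takes finitely many values. By Property 2, the continuous function $s \mapsto d(\psi_sR_\theta)$ takes values in a countable set. Hence it is constant. Using this and Property 1, we get
$$|d(\theta+\tau)-d(\theta)|=|d(\psi_1R_\theta)-d(R_\theta)| \leq 2|\tau|(m+2\eta).$$
Let $\tau \to 0$ and then $\eta \to 0$.
\endproof

\subsection{The End of the Proof}

Combining Lemma \ref{ends}, Lemma \ref{slope} and Equation \ref{mE}, we see that
\begin{equation}
\label{integral}
A \leq d(0)-d(2\pi/3) \leq \frac{3}{\pi}\int_0^{2\pi/3}E(\theta)\,d\theta
\end{equation}
for every real analytic Jordan loop.

Now let $\gamma$ be arbitrary. Take a conformal map from the unit disc onto the interior of $\gamma$, and let $\gamma_n$ be the image of the circle of radius $1-1/n$. These loops are real analytic. They converge to $\gamma$ by Carath\'eodory's theorem, and the areas they enclose converge to $A$.

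Let $E_n$ be the function associated to $\gamma_n$. These functions are uniformly bounded. For fixed $\theta$, any sequence of affine maps carrying $S_\theta$ into $\gamma_n$ has a subsequence converging to an affine map which carries $S_\theta$ into $\gamma$. The determinant is continuous, so
$$\limsup_{n \to \infty} E_n(\theta) \leq E(\theta).$$
The same compactness shows that $E$ is upper semicontinuous, and hence measurable. By Fatou's lemma, Equation \ref{integral} holds for $\gamma$. This is the first statement of Theorem \ref{jordan}.

Finally, the area of a Steiner ellipse is $4\pi/(3\sqrt 3)$ times the area of its triangle. So $E \leq 4\pi M/(3\sqrt 3)$, while the integral of $E$ is at least $\pi A/3$. The set where $E>0$ therefore has measure at least $\sqrt 3A/(4M)$. This finishes the proof of Theorem \ref{jordan}.

\newpage

\section{References}

\begingroup
\parindent=0pt
\parskip=8pt

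[{\bf AA}] A. Akopyan and S. Avvakumov, {\it Any cyclic quadrilateral can be inscribed in any closed convex smooth curve\/}, Forum of Mathematics, Sigma {\bf 6} (2018)

[{\bf AI}] T. Asano and Y. Ike, {\it The rectifiable rectangular peg problem\/}, arXiv:2412.21057

[{\bf B}] A. S. Besicovitch, {\it Measure of asymmetry of convex curves\/}, J. London Math. Soc. {\bf 23} (1948)

[{\bf CO}] C.-H. Cho and Y.-G. Oh, {\it Floer cohomology and disc instantons of Lagrangian torus fibers in Fano toric manifolds\/}, Asian J. Math. {\bf 10} (2006)

[{\bf EP}] D. Eisenbud and S. Popescu, {\it The projective geometry of the Gale transform\/}, J. Algebra {\bf 230} (2000)

[{\bf F}] A. Floer, {\it Witten's complex and infinite-dimensional Morse theory\/}, J. Differential Geom. {\bf 30} (1989)

[{\bf FOOO1}] K. Fukaya, Y.-G. Oh, H. Ohta and K. Ono, {\it Lagrangian Intersection Floer Theory: Anomaly and Obstruction\/}, AMS/IP (2009)

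[{\bf FOOO2}] K. Fukaya, Y.-G. Oh, H. Ohta and K. Ono, {\it Displacement of polydisks and Lagrangian Floer theory\/}, J. Symplectic Geom. {\bf 11} (2013)

[{\bf GL1}] J. E. Greene and A. Lobb, {\it The rectangular peg problem\/}, Ann. of Math. {\bf 194} (2021)

[{\bf GL2}] J. E. Greene and A. Lobb, {\it Cyclic quadrilaterals and smooth Jordan curves\/}, Invent. Math. {\bf 234} (2023)

[{\bf GL3}] J. E. Greene and A. Lobb, {\it Polynomial inscriptions\/}, preprint (2024)

[{\bf GL4}] J. E. Greene and A. Lobb, {\it Jordan curves inscribe a positive measure of rectangles\/}, arXiv:2604.17116

[{\bf M1}] B. Matschke, {\it A survey on the Square Peg Problem\/}, Notices of the A.M.S. {\bf 61} (2014)

[{\bf M2}] B. Matschke, {\it Quadrilaterals inscribed in convex curves\/}, arXiv:1801.01945

[{\bf Mak}] V. V. Makeev, {\it Affine-inscribed and affine-circumscribed polygons and polytopes\/}, J. Math. Sci. {\bf 91} (1998)

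[{\bf O1}] Y.-G. Oh, {\it Floer cohomology of Lagrangian intersections and pseudo-holomorphic disks I\/}, Comm. Pure Appl. Math. {\bf 46} (1993); {\it Addendum\/}, {\bf 48} (1995)

[{\bf O2}] Y.-G. Oh, {\it Floer cohomology, spectral sequences, and the Maslov class of Lagrangian embeddings\/}, Int. Math. Res. Not. (1996)

[{\bf P}] M. Po\'zniak, {\it Floer homology, Novikov rings and clean intersections\/}, Northern California Symplectic Geometry Seminar, A.M.S. (1999)

[{\bf S}] R. E. Schwartz, {\it Rectangle Sweepouts and Coincidences\/}, arXiv:1809.03070

[{\bf T}] T. Tao, {\it An integration approach to the Toeplitz square peg problem\/}, Forum of Mathematics, Sigma {\bf 5} (2017)

[{\bf U}] M. Usher, {\it Hofer's metrics and boundary depth\/}, Ann. Sci. \'Ec. Norm. Sup\'er. {\bf 46} (2013)

[{\bf VZ}] S. Vre\'cica and R. \v Zivaljevi\'c, {\it Fulton--MacPherson compactification, cyclohedra, and the polygonal pegs problem\/}, Israel J. Math. {\bf 184} (2011)

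\endgroup

\end{document}
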